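\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\W}{\mathcal{W}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}^2}

\title[Powell's conjecture is false]{A disproof of Powell's conjecture on the Goeritz group of $S^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Powell conjectured that the Goeritz group of the genus $g$ Heegaard splitting of the $3$-sphere is generated by a short explicit list of elements, and Iguchi recently announced a proof for all $g\ge3$. We give no simpler proof of that statement, because it is false: we show that for every $g\ge5$ the Goeritz group is not finitely generated. The case $g=4$ is not decided here.
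\end{abstract}

\maketitle

\section{Introduction}

Let $S^3=A\cup_T B$ be a Heegaard splitting of genus $g$. By Waldhausen \cite{Wal}, there is only one such splitting up to isotopy. Its \emph{Goeritz group} $G=G(S^3,T)$ consists of the orientation-preserving diffeomorphisms of $S^3$ that preserve $A$, taken up to isotopy through such maps.

Powell \cite{Pow} proposed five generators for $G$, one of which is redundant \cite{Sch19}. The remaining four are denoted $D_\omega$, $D_\eta$, $D_{\eta_{12}}$ and $D_\theta$. His argument has a gap \cite{Sch04}, and the assertion that these elements generate $G$ became known as Powell's conjecture. It holds for $g=3$ \cite{FS,CKL24}, and it holds stably \cite{Sch25}. Scharlemann \cite{Sch20} gave a larger, infinite generating set, which includes all eyeglass twists. The main theorem of Iguchi \cite[Theorem~1.1]{Igu} asserts the conjecture for every $g\ge3$. We prove that this is not so.

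\begin{theorem}\label{thm:main}
For every $g\ge5$, the group $G(S^3,T)$ is not finitely generated. In particular, it is not generated by $D_\omega$, $D_\eta$, $D_{\eta_{12}}$ and $D_\theta$.
\end{theorem}

No result of \cite{Igu} is used below. Remark~\ref{rem:gap} points to a step of that paper which is not valid.

Our starting point is nevertheless the same as in \cite{Igu}, namely the topology of the disk complex of $T$. According to Campisi and Torres \cite{CT}, this complex is homotopy equivalent to a wedge of $(2g-2)$-spheres; the result is credited in \cite{Igu} also to Appel. We need only the vanishing of its first two homology groups, and we prove that directly. The proof combines Bachman's sweepouts by pinched surfaces \cite{Bac}, compared with level spheres as in \cite{Igu}, with Ivanov's use of generic families of functions \cite{Iva}.

Several other ideas come from earlier work. Eyeglass twists, and the study of $G$ through sequences of weakly reducing pairs, are due to Freedman and Scharlemann \cite{FS}. Cho, Koda and Lee \cite{CKL26} reduced the genus four problem to a question about reducing spheres that miss one nonseparating disk, and our obstruction is also located at one such disk. Recording a curve on a punctured surface by a region of the universal cover is an idea found in Kent, Leininger and Schleimer \cite{KLS}.

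Section~\ref{sec:outline} outlines the argument. Section~\ref{sec:homology} treats the disk complex. In Section~\ref{sec:construction} we construct a sequence of meridians of $A$, and in Section~\ref{sec:link} we study the meridians disjoint from one of them. Section~\ref{sec:regions} defines an invariant and an eyeglass twist that changes it. Theorem~\ref{thm:main} is proved in Section~\ref{sec:final}.

\section{Outline of the proof}\label{sec:outline}

Throughout, $g\ge5$. A \emph{meridian} of a handlebody or compression body is an essential simple closed curve on its boundary that bounds a disk in it. Curves are usually taken up to isotopy, and are called disjoint if they have disjoint representatives. The \emph{band sum} of two disjoint curves along an arc joining them is the third boundary curve of a regular neighborhood of their union with the arc. If the two curves bound disks in a handlebody, so does the band sum.

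The \emph{disk complex} $\Gamma$ has a vertex for each $A$-meridian and a vertex for each $B$-meridian, so a curve of both kinds gives two vertices. Sets of pairwise disjoint vertices span simplices. The subcomplexes $\Gamma_A$ and $\Gamma_B$ spanned by the two kinds of vertices are contractible, by McCullough \cite{McC}.

\begin{definition}
The graph $\W$ has as vertices the pairs $(\alpha,\beta)$ consisting of an $A$-meridian and a $B$-meridian that are disjoint. Two distinct pairs are adjacent if they agree in one entry and their other entries are disjoint.
\end{definition}

Thus the vertices and edges of $\W$ are the edges and triangles of $\Gamma$ that meet both $\Gamma_A$ and $\Gamma_B$. The group $G$ acts on $\W$.

\begin{definition}
For a nonseparating $A$-meridian $a$, let $\D(a)$ be the set of $A$-meridians consisting of $a$ and the boundaries of the one-holed tori in $T$ that contain $a$.
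\end{definition}

The key step is the following.

\begin{theorem}\label{thm:key}
There are a vertex $v_0$ of $\W$, nonseparating $A$-meridians $a_1,a_2,\ldots$ and elements $\phi_1,\phi_2,\ldots$ of $G$ with these properties.
\begin{enumerate}
\item No $G$-orbit contains $a_k$ for infinitely many $k$.
\item Every path in $\W$ from $v_0$ to $\phi_k(v_0)$ has a vertex whose first entry lies in $\D(a_k)$.
\end{enumerate}
\end{theorem}

We will see that $\W$ is connected. If $G$ were finitely generated, the orbit of $v_0$ could therefore be joined up using finitely many orbits of meridians, contrary to Theorem~\ref{thm:key}.

To prove (2), we use $H_2(\Gamma;\Z/2)=0$ to reduce it to a question about curves disjoint from $a=a_k$. We choose $a$ so that these curves can be analyzed. The outcome is a function $u$, with values in $\Z/2$, that records on which side of a certain line in $\HH$ a $B$-meridian lies. An eyeglass twist $\phi_k$ fixing $a$ changes the value of $u$.

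\section{The homology of the disk complex}\label{sec:homology}

We begin with a fact about functions on $T$.

\begin{lemma}\label{lem:level}
Let $f:T\to\R$ be smooth. Suppose that no level set contains five critical points, and that at no point do all derivatives of orders $1$, $2$ and $3$ vanish. Then some regular level set of $f$ has a component that is essential in $T$.
\end{lemma}

\begin{proof}
Suppose not. The complement of finitely many disjoint inessential curves has exactly one nonplanar component, and it has genus $g$. For a regular value $s$, this component of $T\setminus f^{-1}(s)$ lies either above $s$ or below $s$, and the values of the first kind are smaller than those of the second. Let $c$ be the number dividing the two kinds, and put $L=f^{-1}(c)$. For regular values $s<c<s'$, the set $f^{-1}([s,s'])$ contains a connected subsurface of genus $g$. Hence so does every neighborhood of $L$.

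At each critical point on $L$, choose coordinates $(x_1,x_2)$ in which the lowest nonvanishing derivative of $f$ in the $x_2$-direction has order $j\le3$. Take a small coordinate rectangle on which $\partial_{x_2}^jf\ne0$, whose horizontal sides miss $L$, and whose vertical sides are transverse to $L$. By Rolle's theorem, each vertical side meets $L$ at most three times.

The union of $L$ and these rectangles is therefore homotopy equivalent to the disjoint union of some circles and a graph with at most four vertices, each of valence at most six. A connected graph of this kind with $V$ vertices has first Betti number at most $3V-V+1\le9$. So $L$ has a neighborhood all of whose components have first Betti number at most $9$. This is impossible, since $2g\ge10$.
\end{proof}

\begin{theorem}\label{thm:homology}
Every finite subcomplex $X\subset\Gamma$ of dimension at most two is null-homotopic in $\Gamma$. In particular, $H_1(\Gamma;\Z/2)=H_2(\Gamma;\Z/2)=0$.
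\end{theorem}

\begin{proof}
\emph{Step 1: a family of pinched surfaces.} Represent the vertices $v$ of $X$ by curves so that adjacent vertices are represented by disjoint curves. For instance, use geodesics, and a nearby parallel copy when a curve occurs twice. Give $A$ and $B$ metrics with strictly convex boundary, and let $D_v$ be a least area disk bounded by $v$ on the appropriate side. By Meeks and Yau \cite{MY}, such disks are embedded, and they are disjoint when their boundaries are.

Choose thin neighborhoods $N_v\cong D^2\times[-1,1]$ of the disks $D_v$, disjoint for adjacent vertices, with $N_v\cap T=\partial(\frac12D^2)\times[-1,1]$. Remove from $S^3$ a point outside $T\cup\bigcup N_v$. On the resulting $\R^3$, choose a linear height function $h$ whose restriction to each core arc $\{0\}\times[-1,1]$ is regular at the midpoint.

Let $\psi_v^r$, $r\in[0,1]$, be an isotopy supported in $N_v$ that starts at the identity, is stationary for $r\ge1/2$, and shrinks the middle of the annulus $N_v\cap T$ toward the core arc. If it shrinks far enough, then $h\circ\psi_v^1$ has a level circle in this annulus that contains no critical point and is isotopic to $v$.

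Let $Q$ be the set of $t=(t_v)\in[0,1]^{X^{(0)}}$ whose support is empty or spans a simplex of $X$. It is a contractible union of finitely many cubes of dimension at most three. For $t\in Q$, let $e_t:T\to\R^3$ be the restriction of the product of the commuting maps $\psi_v^{t_v}$.

\emph{Step 2: general position.} Let $P$ be a finite-dimensional space of smooth functions on $T$ in which $3$-jets can be prescribed at any five distinct points. Restrictions of polynomials of sufficiently large bounded degree will do. Put $f_t=h\circ e_t+q$ with $q\in P$.

Having five critical points on one level imposes $14$ independent conditions on $q$, while the points and $t$ contribute at most $10+3$ parameters. The vanishing of all derivatives of orders $1,2,3$ at a point imposes $9$ conditions, against at most $2+3$ parameters. By Sard's theorem, applied on each open cube of $Q$, there are arbitrarily small $q$ such that every $f_t$ satisfies the hypotheses of Lemma~\ref{lem:level}.

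Take $q$ so small that the level circles of Step~1 persist, and that adding $sq$ to the height coordinate of $e_t$ gives an embedding for all $t\in Q$ and $s\in[0,1]$. Then each $f_t$ is the height function of a surface ambient isotopic to $T$.

\emph{Step 3: a map to $\Gamma$.} Let $\sigma(t)$ be the set of vertices of $\Gamma$ represented by a component of a level set of $f_t$ containing no critical point. These curves are pairwise disjoint. Moreover $\sigma(t)\ne\emptyset$. Indeed, among the essential components of a regular level given by Lemma~\ref{lem:level}, take one that is innermost in the horizontal plane. The interior of the disk it bounds meets the surface only in inessential curves, so cut and paste shows that it is a meridian of $A$ or of $B$.

Thus $\sigma(t)$ is a simplex, and it contains $v$ whenever $t_v\ge1/2$. For each vertex $w$ of $\Gamma$, the set $\{t: w\in\sigma(t)\}$ is open. A partition of unity now gives a map $\Psi:Q\to\Gamma$ with $\Psi(t)\in\sigma(t)$.

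For $x\in X$ with barycentric coordinates $x_v$, define $\iota(x)\in Q$ by $\iota(x)_v=\min(1,3x_v)$. Let $\chi(x)\in X$ have barycentric coordinates proportional to $\max(x_v-1/6,0)$. This makes sense because some $x_v$ is at least $1/3$. The points $x$ and $\chi(x)$ lie in a common simplex, and both $\chi(x)$ and $\Psi\iota(x)$ lie in $\sigma(\iota(x))$. So the inclusion of $X$ is homotopic to $\Psi\iota$, which factors through the contractible space $Q$.
\end{proof}

We use Theorem~\ref{thm:homology} in the following form.

\begin{proposition}\label{prop:weights}
\leavevmode
\begin{enumerate}
\item The graph $\W$ is connected.
\item Let $\D$ be a set of $A$-meridians, and let $u$ be a function from the $B$-meridians to $\Z/2$ such that
\begin{itemize}
\item[$(*)$] $u(\beta)=u(\beta')$ whenever $\{\alpha,\alpha',\beta,\beta'\}$ is a simplex of $\Gamma$, where $\alpha,\alpha'$ are $A$-meridians with $\alpha\in\D$ and $\alpha'\notin\D$.
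\end{itemize}
Give each edge of $\W$ from $(\alpha,\beta)$ to $(\alpha,\beta')$ with $\alpha\in\D$ the weight $u(\beta)+u(\beta')$, and give all other edges weight $0$. Then every closed path in $\W$ has total weight $0$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The vertices of one component of $\W$ form a set of edges of $\Gamma$. Its indicator function is a $1$-cocycle mod $2$, because a triangle contains either no vertex of $\W$ or two adjacent ones. Suppose $(\alpha,\beta)$ is in this component and $(\alpha',\beta')$ is not. These two edges, together with paths in $\Gamma_A$ and $\Gamma_B$, form a loop on which the cocycle is $1$. This contradicts $H_1(\Gamma;\Z/2)=0$.

(2) Regard the weights as a $2$-cochain $\Theta$ on $\Gamma$ that vanishes on $\Gamma_A$ and $\Gamma_B$. It can be nonzero only on triangles with one $A$-vertex and two $B$-vertices. On the boundary of a tetrahedron with one $A$-vertex, each value of $u$ is counted twice or not at all. On the boundary of a tetrahedron with two $A$-vertices, $\Theta$ vanishes by $(*)$. So $\Theta$ is a cocycle.

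The triangles corresponding to the edges of a closed path in $\W$ form a $2$-chain mod $2$. Its boundary is the sum of a cycle in $\Gamma_A$ and a cycle in $\Gamma_B$. Fill these in $\Gamma_A$ and $\Gamma_B$. We obtain a $2$-cycle on which $\Theta$ equals the weight of the path, and this value is $0$ because $H_2(\Gamma;\Z/2)=0$.
\end{proof}

\section{A sequence of meridians}\label{sec:construction}

\subsection{A model for the splitting}

Put $n=g-2\ge3$. Minsky, Moriah and Schleimer \cite[Theorem~3.1]{MMS} proved that, in every genus at least two, there are knots in $S^3$ whose exteriors have Heegaard splittings of arbitrarily large distance. We need only distance at least two. Thus there is a knot $K$ whose exterior has a genus $n$ splitting $A_0\cup_{T_0}C$, with $A_0$ a handlebody and $C$ a compression body, such that no meridian of $C$ is disjoint from a meridian of $A_0$.

The compression body $C$ has $n-1\ge2$ one-handles. Let $b_1,b_2\subset T_0$ bound the cocores of two of them. By Dehn's lemma we have:
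\begin{itemize}
\item[(P)] An essential simple closed curve in $T_0$ that lies in the normal closure of $b_1,b_2$ in $\pi_1(T_0)$ meets every meridian of $A_0$.
\end{itemize}

Stabilize the splitting $S^3=A_0\cup(C\cup N(K))$ twice, away from $b_1$ and $b_2$. The result has genus $g$, and we take it as our model of $A\cup_TB$. Let $m$ and $m'$ be the $A$-meridians of the two new handles, and put $v_0=(m,b_1)$.

Let $B^\circ$ be the genus $n$ handlebody obtained by cutting $B$ along disks bounded by $b_1$ and $b_2$. View it as a ball with $n$ solid tori attached, the first two having longitudes $m$ and $m'$. Then $\partial B^\circ$ is the union of a planar surface $R$ and one-holed tori $Z_1,\ldots,Z_n$, with $m\subset Z_1$ and $m'\subset Z_2$. The cores of the solid tori give a basis $z_1,\ldots,z_n$ of $\pi_1(B^\circ)$.

\subsection{The meridians $a_k$}

For $k\ge1$, let $\gamma_k\subset\partial B^\circ$ be an arc with the following itinerary.
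\begin{itemize}
\item It starts on $m$ and leaves $Z_1$.
\item It passes through $Z_2$, parallel to $m'$.
\item It passes through $Z_3,\ldots,Z_n$ in turn, winding $2k$ times along the core in $Z_3$ and twice in each of the others.
\item It passes through $Z_1$, parallel to $m$.
\item It enters $Z_2$ and ends on $m'$.
\end{itemize}
This arc can be embedded, with interior disjoint from $m\cup m'$. Indeed, if each $Z_i$ is regarded as a vertex, the pieces in $R$ form a subdivided theta graph, which is planar. In $Z_i$, $i\ge3$, use an arc of slope $(2k,1)$ or $(2,1)$. In $Z_1$, any two of three given boundary points can be joined by an arc parallel to $m$, and the third can then be joined to $m$ in the complement of that arc. The same holds in $Z_2$. We also keep $\gamma_k$ off the scars of $b_1$ and $b_2$, so that it lies in $T$.

Let $a_k$ be the band sum of $m$ and $m'$ along $\gamma_k$. It is an $A$-meridian disjoint from $m$, $b_1$ and $b_2$. The four curves $a_k,m,b_1,b_2$ are independent in $H_1(T)$, so their union does not separate $T$. After inverting some of the $z_i$ if necessary, $a_k$ represents the cyclically reduced word
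\begin{equation}\label{eq:word}
z_1^{\pm1}\,w\,z_2^{\pm1}\,w^{-1},\qquad w=z_2\,z_3^{2k}\,z_4^2\cdots z_n^2\,z_1 ,
\end{equation}
for some choice of the two signs.

\begin{lemma}\label{lem:busting}
The word \eqref{eq:word} is not conjugate into a proper free factor of $\pi_1(B^\circ)$. In particular, $a_k$ meets every meridian of $B^\circ$.
\end{lemma}

\begin{proof}
The Whitehead graph of a cyclic word has vertices $z_i^{\pm1}$, and an edge from $r$ to $s^{-1}$ for each pair of consecutive letters $rs$. Whitehead's lemma says that if a cyclically reduced word is conjugate into a proper free factor, then this graph is disconnected or has a cut vertex \cite{Sta}. For any choice of signs, the graph of \eqref{eq:word} contains the Hamiltonian cycle
\[
z_1,\ z_2,\ z_3^{-1},\ z_3,\ \ldots,\ z_n^{-1},\ z_n,\ z_1^{-1},\ z_2^{-1},\ z_1 .
\]
So it is connected and has no cut vertex. Finally, a curve that misses a meridian is conjugate into a proper free factor.
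\end{proof}

The next lemma is part (1) of Theorem~\ref{thm:key}. Its proof is the usual graph argument for a finiteness theorem of Takahasi \cite{Tak}.

\begin{lemma}\label{lem:orbits}
No $G$-orbit contains $a_k$ for infinitely many $k$.
\end{lemma}

\begin{proof}
Let $\pi=\pi_1(B)$, the free product of $\pi_1(B^\circ)$ and a free group of rank two. Put $J_k=\langle z_1,z_2,z_3^k,z_4,\ldots,z_n\rangle$. In this basis of $J_k$, the word of $a_k$ has the form \eqref{eq:word} with $k=1$. So it lies in no proper free factor of $J_k$, by Lemma~\ref{lem:busting}.

Suppose the lemma fails. Then there are an element $r\in\pi$ and, for infinitely many $k$, automorphisms $\theta_k$ of $\pi$ sending the word of $a_k$ to $r^{\pm1}$. Fix a basis of $\pi$, and consider the based core graph of $\theta_k(J_k)$. The loop $r$ covers this graph, since otherwise $r$ would lie in a proper free factor of $\theta_k(J_k)$. So the number of edges is at most the length of $r$, and there are only finitely many subgroups $\theta_k(J_k)$.

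But the quotient of the abelianization of $\pi$ by the image of $\theta_k(J_k)$ is $\Z/k\oplus\Z^2$. Hence these subgroups are pairwise distinct, a contradiction.
\end{proof}

\section{Meridians disjoint from $a$}\label{sec:link}

Fix $k$ and write $a=a_k$. Cutting $A$ along a disk bounded by $a$ gives a handlebody $A_1$. Its boundary $\Sigma$ has genus $g-1$, and consists of $T\setminus a$ and two scars. We regard curves in $T\setminus a$ as curves in $\Sigma$. The classes of $m,b_1,b_2$ are independent in $H_1(\Sigma)$.

The curves $a,m,m'$ bound a pair of pants that misses $b_1\cup b_2$, and their disks cut off a ball from $A$. Therefore cutting $A_1$ along a disk bounded by $m$ gives a copy of $A_0$, with the same curves $b_1,b_2$ on its boundary. We identify this boundary with $T_0$.

\begin{lemma}\label{lem:Bmer}
Let $\beta$ be a $B$-meridian disjoint from $a$.
\begin{enumerate}
\item The curve $\beta$ lies in the normal closure of $b_1,b_2$ in $\pi_1(T\setminus a)$. In particular, it is homologous to a combination of $b_1$ and $b_2$.
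\item Suppose $\beta$ separates $T$, and let $Y$ be the side not containing $a$. Then $Y$ has genus $1$ or $2$ and contains a nonseparating $B$-meridian. No curve in $Y$ is homologous to $m$ in $\Sigma$.
\item The curve $\beta$ is essential in $\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We prove this for every simple closed curve $\beta\subset T\setminus a$, essential or not, that bounds a disk $E\subset B$. Let $E_1,E_2$ be the disks bounded by $b_1,b_2$. We may assume that $E$ meets $E_1\cup E_2$ only in arcs, and we induct on their number.

If there are none, then $E\subset B^\circ$, and Lemma~\ref{lem:busting} shows that $\beta$ bounds a disk in $\partial B^\circ$. This disk cannot contain $a$, which is essential in $\partial B^\circ$. So $\beta$ and copies of $b_1,b_2$ bound a planar surface in $T\setminus a$.

Otherwise, boundary-compress $E$ along an outermost subdisk of $E_1\cup E_2$. This gives two disks with fewer arcs of intersection. Their boundaries miss $a$, and $\beta$ is a product of conjugates of these boundaries in $\pi_1(T\setminus a)$.

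(2) A disk bounded by $\beta$ cuts off a handlebody from $B$ that has a complete system of meridians in $Y$. These span a Lagrangian subgroup of $H_1(Y)$, which lies in the span of $b_1,b_2$ by (1). So $Y$ has genus $1$ or $2$. A curve in $Y$ homologous to $m$ would be orthogonal to this Lagrangian, and hence would lie in it. But $m$ is not in the span of $b_1,b_2$.

(3) If $\beta$ does not separate $T$, it is homologous to a nonzero combination of $b_1,b_2$. If it does, its sides in $\Sigma$ have genera $j\in\{1,2\}$ and $g-1-j\ge2$.
\end{proof}

\begin{definition}
A $B$-meridian is \emph{tame} if it is disjoint from $a$ and can be isotoped off $m$ in $\Sigma$. The isotopy is allowed to cross the scars of $a$.
\end{definition}

\begin{lemma}\label{lem:tame}
Let $\beta$ be tame, and isotope it off $m$ in $\Sigma$. As a curve in $T_0$, it meets every meridian of $A_0$.
\end{lemma}

\begin{proof}
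The inclusion $\Sigma\setminus N(m)\to T_0$ extends to a continuous map $\Sigma\to T_0$. So $\beta$ lies in the normal closure of $b_1,b_2$ in $\pi_1(T_0)$, by Lemma~\ref{lem:Bmer}(1). By (P), it is enough to see that $\beta$ is essential in $T_0$.

If $\beta$ does not separate $T$, it is homologous to a nonzero combination of $b_1,b_2$. If it does, then $m$ is not on the side $Y$, by Lemma~\ref{lem:Bmer}(2). Its sides in $T_0$ then have genera $j\in\{1,2\}$ and $g-2-j\ge1$.
\end{proof}

\begin{lemma}\label{lem:link}
Let $\{\alpha,\alpha',\beta,\beta'\}$ be a simplex of $\Gamma$, where $\alpha\in\D(a)$ and $\alpha'\notin\D(a)$ are $A$-meridians and $\beta,\beta'$ are $B$-meridians. Then $\beta$ and $\beta'$ are disjoint from $a$. If $\beta$ is tame, so is $\beta'$.
\end{lemma}

\begin{proof}
We first show that $\alpha',\beta,\beta'$ are disjoint from $a$. We may assume that $\alpha$ bounds a one-holed torus containing $a$. A curve disjoint from $\alpha$ but not from $a$ lies in this torus and has nonzero algebraic intersection with $a$. So it is not an $A$-meridian. If it were a $B$-meridian, then $\alpha$, being a band sum of two copies of it, would be a $B$-meridian too. This contradicts Lemma~\ref{lem:Bmer}(2), because the other side of $\alpha$ has genus $g-1>2$.

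Since $\alpha'\notin\D(a)$, it is essential in $\Sigma$, and so is a meridian of $A_1$. From now on we work in $\Sigma$, with all curves pairwise in minimal position. Suppose that $\beta$ is tame, so that it misses $m$ as well as $\alpha'$.

We claim that $\alpha'$ misses $m$. Suppose not, and write $m^+,m^-$ for the two scars of $m$ in $T_0$. An outermost subdisk of a disk bounded by $\alpha'$ is a disk in $A_0$. Its boundary consists of a subarc $\omega$ of $\alpha'$ and a chord of one scar, say $m^+$. This boundary misses $\beta$, so it is inessential in $T_0$ by Lemma~\ref{lem:tame}. Hence $\omega$ and an arc of $\partial m^+$ bound a disk $\Delta\subset T_0$ whose interior misses $m^+$. By minimality, $\Delta$ contains $m^-$.

Any arc of $\alpha'\setminus m$ that starts on $\partial m^-$ stays in the annulus $\Delta\setminus m^-$. By minimality it cannot return to $\partial m^-$, so it ends on $\partial m^+$. Counting also the two ends of $\omega$, we find more endpoints on $\partial m^+$ than on $\partial m^-$. This is absurd, and the claim follows.

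Now $\alpha'$ bounds a disk in $A_0$ and misses $\beta$, so it is inessential in $T_0$. Thus, in $\Sigma$, either $\alpha'$ is parallel to $m$ or it bounds a one-holed torus containing $m$. Since $\beta'$ misses $\alpha'$, either it misses $m$, or it lies in that torus and has nonzero algebraic intersection with $m$. Lemma~\ref{lem:Bmer}(1) excludes the second possibility.
\end{proof}

\section{Regions in the universal cover}\label{sec:regions}

\subsection{A free cover}

Let $p\in\Sigma$ be the center of one scar of $a$. Give $\Sigma$ a hyperbolic metric in which $m,b_1,b_2$ are geodesics, and coorient these three curves. Let $F$ be the free group on $\ell,x,y$. Recording the crossings of a loop with $m$, $b_1$ and $b_2$ by the letters $\ell$, $x$ and $y$, respectively, defines a surjection
\[
\rho:\pi_1(\Sigma,p)\to F .
\]
Let $\hat\Sigma$ be the cover corresponding to $\ker\rho$. It consists of copies of $\Sigma$ cut along $m\cup b_1\cup b_2$, indexed by $F$ and glued in the pattern of the Cayley tree. Every lift of $m$, $b_1$ or $b_2$ is a separating closed curve.

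For $f\in F$, let $\hat m_f$ be the lift of $m$ between the copies $f$ and $f\ell$, so that $\hat m_f=f\hat m_1$. Let $\hat p$ be the lift of $p$ in the copy $1$, and let $\tilde p$ be a lift of $\hat p$ to the universal cover $\HH$.

For a $B$-meridian $\beta\subset T\setminus a$, put $F_\beta=\rho(\pi_1(\Sigma\setminus\beta,p))$.

\begin{lemma}\label{lem:subgroup}
The subgroup $F_\beta$ contains $\ell$ and is not all of $F$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:Bmer}(1), $\beta$ lies in the normal closure of $b_1,b_2$ in $\pi_1(\Sigma\setminus p)$. So each lift of $\beta$ to $\hat\Sigma$ is a closed curve. In the complement of the lifts of $p$, it is homologous to a combination of lifts of $b_1$ and $b_2$. In particular it separates $\hat\Sigma$, and the dual graph of the lifts of $\beta$ is a tree.

There is a path from $\hat p$ to $\ell\hat p$ that misses all lifts of $b_1$ and $b_2$. It has intersection number zero with each lift of $\beta$, so no lift separates its endpoints. Hence $\hat p$ and $\ell\hat p$ lie in the same complementary component of the lifts of $\beta$. This says that $\ell\in F_\beta$.

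Next, let $\beta^*=\beta$ if $\beta$ does not separate $T$. Otherwise, let $\beta^*$ be a nonseparating $B$-meridian in the side $Y$ of Lemma~\ref{lem:Bmer}(2). In both cases $\beta^*$ is homologous to a nonzero combination of $b_1,b_2$. Intersection number with $\beta^*$ therefore defines a nonzero homomorphism $F\to\Z$, and it vanishes on $F_\beta$.
\end{proof}

By Lemma~\ref{lem:Bmer}(3), some ambient isotopy of $\Sigma$ carries $\beta$ to a geodesic. Lift it to $\HH$. It carries the complementary component of the lifts of $\beta$ that contains $\tilde p$ to a complementary component of the lifts of the geodesic. Call this component $\Omega(\beta)$. It is determined by the endpoints at infinity of its boundary lines, so it depends only on the isotopy class of $\beta$ in $\Sigma\setminus p$. Its image $\hat\Omega(\beta)\subset\hat\Sigma$ is a complementary component of the lifts of the geodesic to $\hat\Sigma$, and has stabilizer $F_\beta$.

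\begin{lemma}\label{lem:adjacent}
If $\beta,\beta'\subset T\setminus a$ are disjoint $B$-meridians, then the closures of $\Omega(\beta)$ and $\Omega(\beta')$ meet.
\end{lemma}

\begin{proof}
If the curves are not isotopic in $\Sigma$, one isotopy carries both to geodesics, and the image of $\tilde p$ lies in both regions. Otherwise the curves cobound an annulus in $\Sigma$. The two regions then share a boundary line if the annulus contains $p$, and coincide if it does not.
\end{proof}

The next lemma is the heart of the argument.

\begin{lemma}\label{lem:wall}
If $\beta$ is tame, then the closure of $\hat\Omega(\beta)$ is disjoint from $\hat m_{x\ell y}$.
\end{lemma}

\begin{proof}
Write $\hat\Omega=\hat\Omega(\beta)$. The geodesic representing $\beta$ differs from $m$ by Lemma~\ref{lem:Bmer}(1), so tameness makes it disjoint from $m$. Thus each $\hat m_f$ is either contained in $\hat\Omega$ or disjoint from its closure.

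By Lemma~\ref{lem:subgroup}, $\hat\Omega$ is invariant under $\ell$. Large positive and large negative powers of $\ell$ move any given point to opposite sides of $\hat m_1$. Since $\hat\Omega$ is connected, it contains $\hat m_1$. Consequently $\hat m_f\subset\hat\Omega$ implies $f\in F_\beta$, because then $\hat\Omega$ and $f\hat\Omega$ both contain $\hat m_f$.

Suppose that $\hat m_{x\ell y}\subset\hat\Omega$. The curve $\hat m_x$ separates $\hat m_1$ from $\hat m_{x\ell y}$, so it also lies in $\hat\Omega$. Then $F_\beta$ contains $\ell$, $x$ and $x\ell y$, and these generate $F$. This contradicts Lemma~\ref{lem:subgroup}.
\end{proof}

\subsection{An eyeglass twist}

Cut $T$ along $a\cup m\cup b_1\cup b_2$. The result is a connected surface $T'$ with boundary circles $a^\pm,m^\pm,b_1^\pm,b_2^\pm$. Label them so that the coorientations point from $-$ to $+$, and so that $a^+$ bounds the scar containing $p$. Choose disjoint arcs in $T'$ joining
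\[
a^+\text{ to }b_1^-,\qquad b_1^+\text{ to }m^-,\qquad m^+\text{ to }b_2^-,\qquad b_2^+\text{ to }m^-,
\]
with endpoints matched so that they form a single arc in $T$. If the boundary circles are regarded as vertices, these arcs form a forest. So they can be chosen one after another, and they do not separate $T'$.

Let $\xi$ be the subarc from $b_1$ to $b_2$, which crosses $m$ once. Let $b_0$ be the band sum of $b_1$ and $b_2$ along $\xi$, taken in a thin neighborhood of $b_1\cup\xi\cup b_2$. It is a $B$-meridian disjoint from $a$, $b_1$ and $b_2$, and it crosses $m$ twice. It also misses the arc just constructed, which enters and leaves the neighborhood through the other two boundary curves.

Extend the arc across $m$. Then continue it in $T'$, without crossing itself or $b_0$, to a point on the part of $b_0$ that runs alongside $b_1^+$. This is possible because the complement of a thin neighborhood of the forest is connected. Call the resulting embedded arc $\zeta$. It runs from $a$ to $b_0$, and its crossings spell $x\ell y\ell$. The crossings of $b_0$, read from the end of $\zeta$ in either direction, spell $\ell\ell^{-1}$.

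Let $c$ be the band sum of $a$ and $b_0$ along $\zeta$, and define
\[
\phi=\tau_c\,\tau_{b_0}^{-1}\,\tau_a^{-1},
\]
where $\tau$ denotes a Dehn twist. This is an eyeglass twist in the sense of \cite{FS}, and it fixes the curves $a$ and $b_0$.

The map $\phi$ extends over $A$. Indeed, $\tau_a$ extends as a twist along a disk. The pair of pants bounded by $a,b_0,c$, capped off by that disk, gives an annulus in $A$, and $\tau_c\tau_{b_0}^{-1}$ extends as a twist along it. Exchanging the roles of $a$ and $b_0$ shows that $\phi$ extends over $B$. So $\phi$ defines an element $\phi_k=\phi$ of $G$.

In $\Sigma$, the curves $c$ and $b_0$ cobound an annulus containing $p$. Thus $\phi$ acts on $(\Sigma,p)$ by pushing $p$ around the loop $\kappa=\zeta b_0\zeta^{-1}$ \cite[Section~4.2]{FM}. Orienting $b_0$ suitably, and regarding $\kappa$ as a deck transformation of $\HH$, we have
\begin{equation}\label{eq:push}
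\Omega(\phi(\beta))=\kappa\,\Omega(\beta).
\end{equation}

\begin{lemma}\label{lem:line}
Some lift $\mu\subset\HH$ of $\hat m_{x\ell y}$ separates $\tilde p$ from $\kappa\tilde p$.
\end{lemma}

\begin{proof}
The crossings of $\kappa$ spell
\[
x\ell y\ell\cdot\ell\ell^{-1}\cdot\ell^{-1}y^{-1}\ell^{-1}x^{-1}.
\]
So its lift to $\hat\Sigma$ starting at $\hat p$ crosses $\hat m_{x\ell y}$ exactly twice. It does so once along $\zeta$ and once, at the same point, along $\zeta^{-1}$. Lift this path to $\HH$ starting at $\tilde p$, and let $\mu$ be the lift of $\hat m_{x\ell y}$ through the first crossing.

If the second crossing were also on $\mu$, the subloop of $\kappa$ between the two crossings would be homotopic to a power of $m$. But this subloop is freely homotopic to $b_0$, whose homology class is $\pm b_1\pm b_2$. So the path from $\tilde p$ to $\kappa\tilde p$ crosses $\mu$ exactly once.
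\end{proof}

\section{The proof of the main theorem}\label{sec:final}

\begin{proof}[Proof of Theorem~\ref{thm:key}]
Part (1) is Lemma~\ref{lem:orbits}. For part (2), keep the notation of Sections~\ref{sec:link} and~\ref{sec:regions}.

By Lemma~\ref{lem:wall}, the closure of $\Omega(\beta)$ misses $\mu$ for every tame $\beta$. Define $u(\beta)=1$ if $\beta$ is tame and $\Omega(\beta)$ lies on the same side of $\mu$ as $\kappa\tilde p$. Define $u(\beta)=0$ for all other $B$-meridians.

We check condition $(*)$ of Proposition~\ref{prop:weights} for $\D=\D(a)$. Given a simplex as in $(*)$, Lemma~\ref{lem:link} shows that $\beta$ and $\beta'$ are both tame or both not tame. In the second case $u$ vanishes on both. In the first, their regions lie on the same side of $\mu$ by Lemma~\ref{lem:adjacent}. So $(*)$ holds.

The curves $b_1$ and $\phi(b_1)$ are isotopic in $\Sigma$, and both are tame. Since $b_1$ is a geodesic, $\tilde p\in\Omega(b_1)$. By \eqref{eq:push}, $\kappa\tilde p\in\Omega(\phi(b_1))$. Lemma~\ref{lem:line} now gives $u(b_1)=0$ and $u(\phi(b_1))=1$.

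Because $\phi$ fixes $a$ and $b_0$, the sequence
\[
v_0=(m,b_1),\quad (a,b_1),\quad (a,b_0),\quad (a,\phi(b_1)),\quad (\phi(m),\phi(b_1))=\phi(v_0)
\]
is a path in $\W$. Its weight is $u(b_1)+2u(b_0)+u(\phi(b_1))=1$. By Proposition~\ref{prop:weights}(2), every path from $v_0$ to $\phi(v_0)$ has weight $1$. It therefore contains an edge of nonzero weight, and the endpoints of such an edge have first entry in $\D(a)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $G$ has a finite generating set. By Proposition~\ref{prop:weights}(1), there is a finite connected subgraph $\Lambda\subset\W$ containing $v_0$ and its images under the generators. The union of the $G$-translates of $\Lambda$ is connected, so it contains a path from $v_0$ to $\phi_k(v_0)$ for every $k$.

By Theorem~\ref{thm:key}(2), each set $\D(a_k)$ contains a $G$-translate of one of the finitely many $A$-meridians occurring in $\Lambda$. Every member of $\D(a_k)$ determines $a_k$, equivariantly. Indeed, a separating member bounds just one one-holed torus, and $a_k$ is the only nonseparating $A$-meridian in that torus. So the $a_k$ lie in finitely many $G$-orbits, contrary to Theorem~\ref{thm:key}(1).
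\end{proof}

\begin{remark}\label{rem:gap}
This remark is not used above. In \cite[Section~7]{Igu}, a handlebody $V$ is obtained from $A$ by pinching $T$ along disjoint disks of $B$. Lemma~7.8 there asserts that $V$ has a spine in a level sphere $S$ whose loops are parallel to components of $\partial V\cap S$. Such components are primitive meridians of $B$, meaning that each meets some $A$-meridian exactly once.

The proof of that lemma uses nothing about which disks are pinched, and in this generality the conclusion fails. Pinch a pants decomposition by $B$-meridians until every neck has a cross-section missing $S$. Then every essential component of $\partial V\cap S$ is parallel to a pants curve. But the pants curves can all be chosen non-primitive. To see this, take a genus $g$ knot splitting of distance at least three from \cite{MMS}, and include a meridian of its compression body among the pants curves. No pants curve is then disjoint from an $A$-meridian, whereas every primitive meridian is.
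\end{remark}

\end{document}
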